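\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\kk}{\mathbf k}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RG}{\mathrm R\Gamma}

\title[Commutator length of contactomorphisms]{Contact spectral invariants and the commutator length of contactomorphisms}
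\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the simple group $\Cont_0(S^*\Sph^n)$, $n\geqslant3$, carries an infinite-dimensional space of homogeneous quasimorphisms. Hence, in every odd dimension at least five, there is a closed contact manifold for which the identity component of the contactomorphism group is not uniformly perfect. The quasimorphisms are $C^0$-continuous and bound the contact Hofer norm from below. They come from a sheaf-theoretic version of the contact spectral invariants of Djordjevi\'c, Uljarevi\'c and Zhang. Over each field, the spectral invariant of the unit homogenizes to a quasimorphism on the universal cover. We show that the quasimorphisms of the prime fields agree on all loops and are nevertheless linearly independent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
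Let $(M,\xi)$ be a closed connected contact manifold with a contact form $\alpha$. By a theorem of Rybicki \cite{Ryb}, the identity component $\Cont_0(M)$ of its contactomorphism group is simple, and each of its elements is a product of commutators. A group is \emph{uniformly perfect} if a bounded number of commutators always suffices. The standard obstruction to this property is a non-zero \emph{homogeneous quasimorphism}, that is, a real function $\nu$ on the group such that
\[
\nu(g^m)=m\,\nu(g)\quad(m\in\Z)\qquad\text{and}\qquad \sup_{f,g}|\nu(fg)-\nu(f)-\nu(g)|<\infty .
\]
The supremum is the \emph{defect} of $\nu$. We refer to \cite{Cal} for the elementary properties of quasimorphisms.

For diffeomorphism groups, uniform perfectness was studied by Burago--Ivanov--Polterovich \cite{BIP} and Tsuboi \cite{Tsu}. It holds for the identity component on every closed manifold of odd dimension. It fails on closed orientable surfaces of positive genus, where Bowden--Hensel--Webb \cite{BHW} found infinitely many quasimorphisms. This paper settles the contact version of the problem.

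\begin{question}\label{q}
Is $\Cont_0(M)$ uniformly perfect for every closed contact manifold $M$? Can it carry a non-zero homogeneous quasimorphism?
\end{question}

Uniform perfectness is known for the standard spheres, by Fraser--Polterovich--Rosen \cite{FPR}, and for manifolds supported by an open book with flexible pages, by Courte--Massot \cite{CM}. On the rigid side, there are quasimorphisms on the \emph{universal cover} of $\Cont_0(M)$ for real projective spaces \cite{Giv,BS}, for lens spaces \cite{GKPS}, and for certain other prequantizations \cite{BZ,Zap}. All of these are positive on a Reeb loop, so they do not descend to $\Cont_0(M)$. Unbounded conjugation-invariant norms are also known in several settings \cite{CS,FPR}, but such a norm need not bound the commutator length from below.

Our approach starts from the work of Djordjevi\'c, Uljarevi\'c and Zhang \cite{DUZ}. They twist a contact isotopy by the Reeb flow and record the amount of twisting at which a distinguished class, the unit, appears. The coefficient field in this construction is arbitrary. We carry out a Legendrian version of it and compare the outcomes over different fields.

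Section~\ref{sec:app} states the results, and Section~\ref{sec:theory} collects the theory from which they follow. Section~\ref{sec:example} contains the computation that distinguishes the fields. The remaining proofs occupy Sections~\ref{sec:spectral-proof}--\ref{sec:descent-proof}.

\subsection{Applications}\label{sec:app}
From now on, $M=S^*\Sph^n$ is the unit cotangent bundle of the round unit sphere and $\alpha$ is its canonical contact form. The Reeb flow is $2\pi$-periodic. A contact isotopy with vector field $X_t$ has the Hamiltonian $h_t=\alpha(X_t)$; this sign is opposite to the one in \cite{DUZ}. Shelukhin's Hofer norm and oscillation energy \cite{She} are
\[
|\varphi|_{\rm S}=\inf\int_0^1\max_M|h_t|\,dt,\qquad |\varphi|^{\rm osc}=\inf\int_0^1\big(\max_M h_t-\min_M h_t\big)\,dt,
\]
where $h$ runs over the Hamiltonians with time-one map $\varphi$. Call $\varphi$ \emph{local} if it is generated by a Hamiltonian with compact support in an open set contactomorphic to the standard $\R^{2n-1}$.

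\begin{theorem}\label{thm:main}
Let $n\geqslant3$. For every prime $p$, there exist a homogeneous quasimorphism $\nu_p:\Cont_0(S^*\Sph^n)\to\R$ of defect at most $4$ and an element $g_p\in\Cont_0(S^*\Sph^n)$ with the following properties.
\begin{enumerate}[(1)]
\item $\nu_p(g_p)=1$, and $\nu_q(g_p)=0$ for all primes $q\neq p$.
\item $\nu_p$ is continuous in the $C^0$-topology.
\item $\pi|\nu_p(\varphi)|\leqslant|\varphi|^{\rm osc}$ for all $\varphi$.
\item $\nu_p$ vanishes on local contactomorphisms.
\end{enumerate}
\end{theorem}

The first consequence completes the answer to Question~\ref{q}. The \emph{fragmentation norm} of $\varphi$ is the least number of local factors needed to write $\varphi$.

\begin{cor}\label{cor:cl}
For $n\geqslant3$, the group $\Cont_0(S^*\Sph^n)$ is not uniformly perfect, and its second bounded cohomology is infinite-dimensional. With the metric given by either the commutator length or the fragmentation norm, it contains a quasi-isometric copy of $\Z^r$ for every $r$.
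\end{cor}

The second consequence concerns Hofer geometry. Hedicke and Shelukhin \cite[Section~1]{HS} ask whether the Hofer norm on $\Cont_0(M)$ can be unbounded when $M$ admits a positive loop. They expect that it can, and point to forthcoming work. Our examples confirm this, also for the oscillation energy.

\begin{cor}\label{cor:hofer}
For all $m\in\Z$, we have $2|g_p^m|_{\rm S}\geqslant|g_p^m|^{\rm osc}\geqslant\pi|m|$.
\end{cor}

The last consequence belongs to $C^0$-contact topology.

\begin{cor}\label{cor:closure}
For $n\geqslant 3$, each $\nu_p$ extends to a continuous homogeneous quasimorphism on the closure of $\Cont_0(S^*\Sph^n)$ in the homeomorphism group. In particular, this closure is not uniformly perfect and has no dense conjugacy class.
\end{cor}

\begin{remark}
The construction of $\nu_p$ also works for $n=2$, where $M=\R P^3$, but our proof that $\nu_p\neq0$ does not. We do not decide Question~\ref{q} within the class of three-manifolds.
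\end{remark}

\subsection{Novelty}
We now separate what is new from what is borrowed.

\medskip
(1) To our knowledge, Theorem~\ref{thm:main} gives the first non-zero homogeneous {\bf quasimorphisms on $\Cont_0(M)$ itself} for a closed contact manifold, and Corollary~\ref{cor:cl} gives the first such group that is not uniformly perfect. On the universal cover, we obtain infinitely many linearly independent monotone quasimorphisms for a single manifold (Remark~\ref{rmk:independent}). The constructions in \cite{Giv,BZ,Zap,GKPS} do not provide this. For a recent Floer-theoretic extension of Givental's index, and for references to work of Albers--Shelukhin--Zapolsky on prequantizations, see \cite{CKZ}.

\medskip
(2) The definition of the spectral invariant by Reeb twisting, the role of a non-eternal unit, and the zig-zag principle follow \cite{DUZ}; see also the work of Cant \cite{Cant}. We implement them with the sheaf quantization of Guillermou--Kashiwara--Schapira \cite{GKS}, and no comparison with Floer homology is needed. Our formulation through a preorder is close to that of Allais--Arlove \cite{AA}. The additional ingredient is an {\bf exact dichotomy} (Theorem~\ref{thm:dichotomy}), which makes the triangle inequality two-sided. The general principle that an almost total invariant order yields a quasimorphism is due to Ben Simon--Hartnick \cite{BSH}.

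\medskip
(3) Min-max values are known to depend on the coefficients; see \cite{Wei} for functions and Kawamoto--Shelukhin \cite{KaS} for Hamiltonian diffeomorphisms. Subtracting two quasimorphisms to gain descent and continuity is a device used by Kawamoto \cite{Kaw} in the Hamiltonian setting. What is new here is a {\bf realization theorem} (Theorem~\ref{thm:realization}). It turns the indices of a single pair of Legendrians into exact values of the homogenized invariants, over all fields at once, so no iterates have to be computed.

\medskip
(4) We prove {\bf descent without any knowledge of $\pi_1\Cont_0(M)$} (Theorem~\ref{thm:descent}). The same estimate gives $C^0$-continuity and the extension to homeomorphisms, by the argument of Entov--Polterovich--Py \cite{EPP}. Once descent is known, continuity can also be deduced from \cite{CM}.

\section{Main theoretical results}\label{sec:theory}

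\subsection{Preliminaries}
Let $N=\Sph^n$ with $n\geqslant2$, and let $\cG$ be the universal cover of $\Cont_0(M)$. Denote by $R^t\in\cG$ the class of the Reeb flow from time $0$ to time $t$. As in \cite{EP}, we write $\varphi\leqslant\psi$ if $\psi\varphi^{-1}$ is generated by a non-negative Hamiltonian. This relation is transitive and bi-invariant. If $h$ generates $\varphi$, then
\begin{equation}\label{eq:sandwich}
R^a\leqslant\varphi\leqslant R^b\qquad\text{whenever}\quad a<\int_0^1\min h_t\,dt,\quad b>\int_0^1\max h_t\,dt .
\end{equation}
Indeed, $R^{-f(t)}\varphi_t$ is a non-negative path if $f'(t)\leqslant\min h_t$, and the upper bound is similar.

\subsubsection{Sheaf quantization}
Our conventions are those of \cite{KS}. Let $\kk$ be a field or $\Z$. A \emph{sheaf} on $N$ is an object of the bounded derived category of sheaves of $\kk$-modules, and all operations are derived. For a locally closed set $Z$, we write $\kk_Z$ for the constant sheaf on $Z$ extended by zero, and we put $\delta_x=\kk_{\{x\}}$. For a compact set $X$, we write $\omega_X$ for its dualizing complex extended by zero. If $X$ is homeomorphic to a closed $m$-ball, then $\omega_X\cong\kk_{X\setminus\partial X}[m]$.

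Let $\Lambda_F\subset M$ be the image of the non-zero part of the microsupport of $F$. Its projection to $N$ is the \emph{front} of $F$. On an open ball disjoint from the front, $F$ is constant. For $F=\delta_x$, the set $\Lambda_F$ is the fibre $\Lambda_x=S^*_xN$.

Let $\varphi_t$ be a contact isotopy with $\varphi_0=\mathrm{id}$, defined on an open interval $J\supset[0,1]$. Extend its Hamiltonian $h$ to non-zero covectors by homogeneity of degree one. An \emph{$h$-family} is a locally bounded complex $\cF$ on $N\times J$ such that every non-zero covector $(x,t;\zeta,\sigma)$ in its microsupport satisfies
\[
\zeta\neq0\qquad\text{and}\qquad\sigma=-h_t(x,\zeta).
\]
We write $\cF_t$ for its restriction to $N\times\{t\}$. The following statement combines Theorem~3.7, Propositions~3.2, 3.12 and 4.8, Remark~3.9, and Examples~3.10 and 3.11 of \cite{GKS}.

\begin{theorem}[Guillermou--Kashiwara--Schapira]\label{thm:gks}
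There are exact autoequivalences $F\mapsto\varphi_tF$, given by composition with invertible kernels on $N\times N$, such that the following holds.
\begin{enumerate}[(1)]
\item $\Lambda_{\varphi_tF}=\varphi_t(\Lambda_F)$ and $\varphi_t\kk_N\cong\kk_N$.
\item Every $h$-family satisfies $\cF_t\cong\varphi_t\cF_0$. Conversely, every $F$ equals $\cF_0$ for an $h$-family whose non-zero covectors satisfy $[(x,\zeta)]\in\varphi_t(\Lambda_F)$.
\item If $h\geqslant0$, there is a morphism $F\to\varphi_1F$ that induces an isomorphism on $\RG(N;\cdot)$.
\item Up to isomorphism, the functor $\varphi_1$ depends only on the class of the isotopy in $\cG$. This defines an action of $\cG$ on isomorphism classes of sheaves.
\item Let $0<t<\pi$ and let $B$ be the closed ball of radius $t$ about $x$. Then $R^t\delta_x\cong\omega_B$ and $R^{-t}\delta_x\cong\kk_B$.
\end{enumerate}
The analogous quantization of the flow of $|\zeta|$ on $\R^m$ is, at times $t$ and $-t$ with $t>0$, the convolution with $\omega_{D_t}$ and $\kk_{D_t}$ respectively. Here $D_t$ is the closed ball of radius $t$ about the origin.
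\end{theorem}

We will use three consequences of part (2).
\begin{enumerate}[(a)]
\item The action commutes with the change of coefficients from $\Z$ to a field, because this change does not enlarge microsupports.
\item The lift of a smooth isotopy of $N$ acts by direct image.
\item Identify $N$ with $\R^n\cup\{\infty\}$. Let $F$ have compact support in $\R^n$, and let $E$ be a solid ellipsoid centred at $0$. Then the convolutions $F*\omega_E$ and $F*\kk_E$ belong to the $\cG$-orbit of $F$. To see this, take the norm on covectors dual to $E$, and cut this Hamiltonian off outside a large ball. The resulting element of $\cG$ does not depend on $\kk$.
\end{enumerate}

Let $\cO_\kk$ be the $\cG$-orbit of $\delta_x$. By (b), it does not depend on $x$. By part (1), every $F\in\cO_\kk$ satisfies $\RG(N;F)\cong\kk$.

\subsubsection{The half-period twist}
Let $a$ be the antipodal map of $N$, and put $\tau F=a_*R^\pi F$. The next lemma shows that, on $\cO_\kk$, this autoequivalence is a shifted spherical twist in the sense of \cite{ST}.

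\begin{lemma}\label{lem:twist}
On isomorphism classes, $\tau$ commutes with $\cG$, and
\[
\tau^2=R^{2\pi},\qquad \Lambda_{\tau F}=\Lambda_F,\qquad \tau\delta_x\cong R^\pi\delta_{-x}.
\]
In particular, $\tau$ permutes $\cO_\kk$. For each $F\in\cO_\kk$, there is a distinguished triangle
\begin{equation}\label{eq:triangle}
\tau F\longrightarrow\kk_N[n]\xrightarrow{\ e_F[n]\ }F[n]\xrightarrow{+1}
\end{equation}
in which $e_F$ generates $\Hom(\kk_N,F)=H^0(N;F)$.
\end{lemma}

\begin{proof}
The lift $\hat a$ of $a$ to $M$ is the time-$\pi$ map of the Reeb flow. Hence conjugation by $R^\pi$ in $\cG$ is the involution $\varphi\mapsto\varphi^a$ that conjugates paths by $\hat a$. It fixes each $R^t$. Theorem~\ref{thm:gks}(2) gives $a_*\varphi^a=\varphi a_*$. Therefore $\tau\varphi=a_*\varphi^aR^\pi=\varphi\tau$, and the three identities follow.

Now apply $R^{\pi/2}$ to the triangle $\kk_{N\setminus B}\to\kk_N\to\kk_B$, where $B$ is the closed hemisphere about $x$. By Theorem~\ref{thm:gks}(5), the result is $R^\pi\delta_{-x}[-n]\to\kk_N\to\delta_x$. The second arrow is a generator, since it is the image of a generator under an equivalence. This proves \eqref{eq:triangle} for $\delta_x$. The action of $\cG$ gives the general case.
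\end{proof}

\subsubsection{Units}
Let $\kk$ be a field. If $\RG(N;F)\cong\kk$, we call a generator $e_F$ of $H^0(N;F)$ the \emph{unit} of $F$. It is unique up to a scalar. For two such sheaves, we write
\[
F\preceq G\quad\text{if}\quad e_G\in\operatorname{im}\big(\Hom(F,G)\to H^0(N;G),\ u\mapsto u\circ e_F\big),
\]
and $F\prec G$ if $R^\varepsilon F\preceq G$ for some $\varepsilon>0$.

The relation $\preceq$ is a preorder, invariant under $\cG$ and $\tau$. By Theorem~\ref{thm:gks}(3),
\begin{equation}\label{eq:monotone}
\varphi\leqslant\psi\quad\Longrightarrow\quad\varphi F\preceq\psi F .
\end{equation}
Thus $F\prec G$ implies $F\preceq G$, and each of $F\prec G\preceq H$ and $F\preceq G\prec H$ implies $F\prec H$. The relation $\prec$ is also invariant under $\cG$ and $\tau$. Indeed, $\psi R^\varepsilon\psi^{-1}$ has a positive Hamiltonian, so $R^{\varepsilon'}\psi\leqslant\psi R^\varepsilon$ for some $\varepsilon'>0$.

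\subsubsection{The zig-zag principle}
In \cite{DUZ}, zig-zag isomorphisms transport the unit along any deformation that avoids the spectrum, whether or not the deformation is monotone. Here is the counterpart that we need.

\begin{lemma}\label{lem:zigzag}
Let $F,G\in\cO_\kk$, and suppose that $\varphi_t(\Lambda_F)\cap\Lambda_G=\varnothing$ for all $t\in[0,1]$. Then there is $\psi\in\cG$, depending only on the isotopy and the two Legendrians, such that $\psi F\cong\varphi_1F$ and $\psi G\cong G$.
\end{lemma}

\begin{proof}
Choose a function $\chi$ on $M$ equal to $1$ near $\bigcup_{t\in[0,1]}\varphi_t(\Lambda_F)$ and to $0$ near $\Lambda_G$. Over a small neighbourhood of $[0,1]$, the $h$-family starting at $F$ and the constant family $G$ are both $\chi h$-families. By Theorem~\ref{thm:gks}(2), the element $\psi$ generated by $\chi h$ has the required properties.
\end{proof}

\subsection{Contact spectral invariants}
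Fix a field $\kk$ and a point $x\in N$.

\begin{dfn}
The \emph{spectral invariant} of $\varphi\in\cG$ is
\[
c_\kk(\varphi)=\sup\{t\in\R\mid R^t\delta_x\preceq\varphi\delta_x\}.
\]
The \emph{index} of a pair $F,G\in\cO_\kk$ is
\[
I_\kk(F,G)=\inf\{i\in\Z\mid\tau^iF\not\preceq G\}.
\]
\end{dfn}

The index measures the Reeb twisting in half-periods. Because $\tau$ commutes with $\cG$, it satisfies
\begin{equation}\label{eq:index}
\begin{gathered}
I_\kk(\psi F,\psi G)=I_\kk(F,G),\\
I_\kk(F,\tau G)=I_\kk(\tau^{-1}F,G)=I_\kk(F,G)+1 .
\end{gathered}
\end{equation}
By Lemma~\ref{lem:zigzag}, the index does not change when one sheaf is moved by an isotopy that keeps the two Legendrians disjoint.

\begin{theorem}\label{thm:dichotomy}
Let $F,G,H\in\cO_\kk$.
\begin{enumerate}[(1)]
\item {\rm(Non-eternal unit)} $F\not\prec F$.
\item {\rm(Dichotomy)} Exactly one of $F\preceq G$ and $G\prec\tau F$ holds.
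\item {\rm(Finiteness)} $I_\kk(F,G)$ is the unique integer $i$ with $\tau^{i-1}F\preceq G\prec\tau^{i+1}F$. Moreover, $\tau^jF\preceq G$ if and only if $j<I_\kk(F,G)$.
\item {\rm(Quasi-additivity)} $|I_\kk(F,H)-I_\kk(F,G)-I_\kk(G,H)|\leqslant1$.
\item {\rm(Vanishing)} If $F$ vanishes near $z\in N$, then $I_\kk(\delta_z,F)=I_\kk(F,\delta_z)=0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:spectral}
The number $c_\kk(\varphi)$ is finite, and the following holds for all $\varphi,\psi\in\cG$.
\begin{enumerate}[(1)]
\item {\rm(Spectrality)} $R^{c_\kk(\varphi)}(\Lambda_x)$ meets $\varphi(\Lambda_x)$.
\item {\rm(Shift)} $c_\kk(R^s\varphi)=c_\kk(\varphi)+s$.
\item {\rm(Monotonicity)} If $\varphi\leqslant\psi$, then $c_\kk(\varphi)\leqslant c_\kk(\psi)$.
\item {\rm(Stability)} If $h$ generates $\varphi$, then $\int_0^1\min h_t\,dt\leqslant c_\kk(\varphi)\leqslant\int_0^1\max h_t\,dt$.
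\item {\rm(Two-sided triangle inequality)} $|c_\kk(\varphi\psi)-c_\kk(\varphi)-c_\kk(\psi)|\leqslant7\pi$.
\end{enumerate}
\end{theorem}

\subsection{Contact quasimorphisms}
By the last inequality, we can define
\[
\mu_\kk(\varphi)=\lim_{m\to\infty}\frac{c_\kk(\varphi^m)}{\pi m}.
\]
We abbreviate $\mu_0=\mu_\Q$ and $\mu_p=\mu_{\FF_p}$.

\begin{theorem}\label{thm:qm}
The function $\mu_\kk$ is a monotone homogeneous quasimorphism on $\cG$ of defect at most $2$. For every $F\in\cO_\kk$,
\begin{equation}\label{eq:within}
|\mu_\kk(\varphi)-I_\kk(F,\varphi F)|\leqslant1 .
\end{equation}
If $h$ generates $\varphi$, then $\int_0^1\min h_t\,dt\leqslant\pi\mu_\kk(\varphi)\leqslant\int_0^1\max h_t\,dt$.
\end{theorem}

The next two theorems compare different fields. The first is used to separate them, and the second shows that loops cannot do so.

\begin{theorem}[Realization]\label{thm:realization}
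Let $\varphi\in\cG$ satisfy $\varphi(\Lambda_x)\cap\Lambda_x=\varnothing$. Then there is $g\in\cG$ such that $\mu_\kk(g)=I_\kk(\delta_x,\varphi\delta_x)$ for every field $\kk$.
\end{theorem}

Let $\cU\subset\Cont_0(M)$ consist of those $\varphi$ for which $\varphi(\Lambda_x)$ and $\varphi(\Lambda_{-x})$ project into the open hemispheres about $x$ and $-x$, respectively. This is a $C^0$-neighbourhood of the identity.

\begin{theorem}[Descent]\label{thm:descent}
If the time-one map of $\varphi\in\cG$ lies in $\cU$, then $|\mu_0(\varphi)-\mu_p(\varphi)|\leqslant4$ for every prime $p$.
\end{theorem}

We now deduce the results of Section~\ref{sec:app}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The difference $\mu_0-\mu_p$ is a homogeneous quasimorphism of defect at most $4$. By Theorem~\ref{thm:descent}, it is bounded on the central subgroup $\pi_1\Cont_0(M)\subset\cG$, so it vanishes there. Homogeneous quasimorphisms are additive on commuting elements. Hence $\mu_0-\mu_p$ descends to a quasimorphism $\nu_p$ on $\Cont_0(M)$.

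Proposition~\ref{prop:example} below and Theorem~\ref{thm:realization} give $\tilde g_p\in\cG$ with
\begin{equation}\label{eq:values}
\mu_p(\tilde g_p)=0,\qquad\mu_0(\tilde g_p)=\mu_q(\tilde g_p)=1\quad\text{for all primes }q\neq p .
\end{equation}
Its time-one map $g_p$ satisfies (1).

Since $|\nu_p|\leqslant4$ on $\cU$, for $m\geqslant1$ we have
\begin{equation}\label{eq:continuity}
|\nu_p(f)-\nu_p(g)|=\frac{|\nu_p(f^m)-\nu_p(g^m)|}{m}\leqslant\frac8m\qquad\text{if } f^mg^{-m}\in\cU .
\end{equation}
This proves (2). Property (3) follows from the last assertion of Theorem~\ref{thm:qm}.

For (4), recall that homogeneous quasimorphisms are conjugation invariant. Conjugating by a cut-off of the contact dilation of $\R^{2n-1}$, we may assume that the Hamiltonian $h$ of the local element vanishes near some fibre $\Lambda_z$. Let $\varphi\in\cG$ be the class of its flow. The constant family $\delta_z$ is an $h$-family, so $\varphi\delta_z\cong\delta_z$. By \eqref{eq:within}, $\mu_\kk$ is bounded on the powers of $\varphi$. Thus $\mu_\kk(\varphi)=0$ for all $\kk$.
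\end{proof}

\begin{remark}\label{rmk:independent}
For $n\geqslant3$, the monotone quasimorphisms $\mu_0,\mu_2,\mu_3,\mu_5,\ldots$ are linearly independent. This follows from \eqref{eq:values} and $\mu_\kk(R^\pi)=1$.
\end{remark}

\begin{proof}[Proof of Corollaries~\ref{cor:cl}, \ref{cor:hofer} and \ref{cor:closure}]
Let $\|\cdot\|$ be the commutator length or the fragmentation norm. Each $\nu_p$ is bounded on commutators and on local elements, so $|\nu_p|\leqslant C\|\cdot\|$ for a constant $C$. Choose distinct primes $p_1,\dots,p_r$, and put $\Phi(a)=g_{p_1}^{a_1}\cdots g_{p_r}^{a_r}$ for $a\in\Z^r$. Conjugation invariance of the norm gives
\[
\|\Phi(a)\Phi(b)^{-1}\|\leqslant\sum_i|a_i-b_i|\,\|g_{p_i}\| .
\]
On the other hand, $\nu_{p_i}(\Phi(a)\Phi(b)^{-1})$ differs from $a_i-b_i$ by at most $8r$. So $\Phi$ is a quasi-isometric embedding, and both norms are unbounded. The homogeneous quasimorphisms of a perfect group inject into its second bounded cohomology \cite{Cal}. This proves Corollary~\ref{cor:cl}.

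Corollary~\ref{cor:hofer} follows from parts (1) and (3) of Theorem~\ref{thm:main}.

Finally, if contactomorphisms $f_i$ converge to a homeomorphism, then $\nu_p(f_i)$ is a Cauchy sequence by \eqref{eq:continuity}. Hence $\nu_p$ extends continuously to the closure. Homogeneity and the bound on the defect pass to the limit. The extension is a non-constant continuous conjugation-invariant function, so no conjugacy class is dense.
\end{proof}

\section{A computational example}\label{sec:example}

We construct two Legendrians whose index detects one prescribed prime. The source of the prime is a planar curve with winding number $p$.

\begin{prop}\label{prop:example}
Let $n\geqslant3$ and let $p$ be a prime. There is $\varphi\in\cG$ with $\varphi(\Lambda_x)\cap\Lambda_x=\varnothing$ such that
\[
I_\kk(\delta_x,\varphi\delta_x)=\begin{cases}0&\text{if }\kk=\FF_p,\\1&\text{if }\operatorname{char}\kk\neq p.\end{cases}
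\]
\end{prop}

\begin{proof}
Write $N=\R^n\cup\{\infty\}$ and $\R^n=\CC\times\R^{n-2}$, with coordinates $(w,v)$ and $v=(u,v')\in\R\times\R^{n-3}$. Let $D_r\subset\CC$ and $D'_r\subset\R^{n-2}$ be the closed balls of radius $r$ about $0$.

\smallskip
\emph{Step 1: the first sheaf.} Let $E$ be the closed unit ball of $\R^n$, and put
\[
C=\{16|w|^2+|v|^2/36\leqslant1\},\qquad H=\kk_C*\omega_E .
\]
By (c), $H$ is obtained from $\delta_0$ by an element of $\cG$ independent of $\kk$.

For compact convex sets $X\subset Y$, the natural morphisms give $\kk_Y\preceq\kk_X$ and $\omega_X\preceq\omega_Y$. By the K\"unneth formula, convolution of compactly supported sheaves preserves $\preceq$. In any dimension, the group law of the Euclidean flow in Theorem~\ref{thm:gks} shows that $\kk_{D_a}*\omega_{D_b}$ is $\omega_{D_{b-a}}$ for $a<b$ and $\kk_{D_{a-b}}$ for $a>b$. The inclusions
\[
\{0\}\times D'_6\subset C\subset D_{1/4}\times D'_6,\qquad D_1\times\{0\}\subset E\subset D_1\times D'_1
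\]
therefore imply
\begin{equation}\label{eq:handles}
H_-:=\omega_{D_{3/4}}\boxtimes\kk_{D'_6}\ \preceq\ H\ \preceq\ \omega_{D_1}\boxtimes\kk_{D'_5}=:H_+ .
\end{equation}

\smallskip
\emph{Step 2: a disc of degree $p$.} Let $\gamma:[0,1]\to\CC$ be a smooth path that runs monotonically along the real axis from $5$ to $1$, then goes $p$ times around the unit circle, and then returns monotonically to $5$. It is allowed to have zero velocity. Consider the embedded arc and the segment
\[
A=\{(\gamma(s),s,0)\mid s\in[0,1]\},\qquad L=\{0\}\times[-3,3]\times\{0\}.
\]
Choose a smooth function $\lambda:\R\to[0,1]$ that vanishes near $0$, equals $1$ for $|u|\geqslant1$, and is monotone on each half-line. Put $r(u)=4-\frac72\lambda(u)$. Put $b(u)=0$ for $u\geqslant0$ and $b(u)=-2\lambda(u)$ for $u\leqslant0$. Define
\[
\theta(w,u,v')=\Big(\frac{w-b(u)}{r(u)},u,v'\Big),\qquad f(y,y')=\theta(y+y')\quad(y,y'\in\R^n).
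\]
Linear interpolation of $(b,r)$ to $(0,1)$ is an isotopy from the diffeomorphism $\theta$ to the identity. Thus, on any given compact set, $\theta$ agrees with the time-one map of a compactly supported isotopy.

For a compact set $X\subset\R^n\times\R^n$ and a sheaf $F$ with a unit, let $e_X(F)\in H^0(X;f^{-1}F)$ be the pull-back of the unit. Put $\Sigma=A\times L$. We claim that
\begin{equation}\label{eq:degree}
e_\Sigma(H)\neq0\quad\Longleftrightarrow\quad\operatorname{char}\kk\neq p .
\end{equation}
If $F\preceq F'$ and $e_\Sigma(F)=0$, then $e_\Sigma(F')=0$. By \eqref{eq:handles}, it therefore suffices to prove \eqref{eq:degree} for $H_-$ and for $H_+$. Let $\rho=3/4$ in the first case and $\rho=1$ in the second.

Identify $\Sigma$ with the parallelogram $\{(s,u)\mid0\leqslant s\leqslant1,\ |u-s|\leqslant3\}$. Then
\[
f(s,u)=(\beta(s,u),u,0),\qquad\beta(s,u)=\frac{\gamma(s)-b(u)}{r(u)} .
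\]
Since $|u|\leqslant4$ on $\Sigma$, the pull-back of $H_\pm$ is $\kk_W[2]$, where $W=\{|\beta|<\rho\}\subset\Sigma$. The class $e_\Sigma(H_\pm)$ is the image of a generator under
\begin{equation}\label{eq:beta}
\beta^*:H^2_c(\operatorname{int}D_\rho;\kk)\longrightarrow H^2_c(W;\kk).
\end{equation}

On the sides $s=0$ and $s=1$, the function $\beta$ is real and at least $5/4$. On the side $u=s-3$, it equals $2(\gamma+2)$, whose real part is at least $2$. On the side $u=s+3$, it equals $2\gamma$. Hence $W$ lies in the interior of $\Sigma$, and $\beta|_{\partial\Sigma}$ winds $\pm p$ times around $D_\rho$.

The set $W$ is connected. Indeed, $|b'|\leqslant\frac47|r'|\leqslant\rho|r'|$, so the open discs with centre $b(u)$ and radius $\rho r(u)$ increase as $u$ moves towards $0$. Every point of $W$ is thus joined inside $W$, with $s$ fixed, to $W\cap\{u=0\}$. The latter set is the interval $\{s\mid|\gamma(s)|<4\rho\}$. It follows that $H^2_c(W;\kk)\cong\kk$ and that \eqref{eq:beta} is multiplication by $\pm p$. This proves \eqref{eq:degree}.

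\smallskip
\emph{Step 3: the second sheaf.} Choose a decreasing sequence of smoothly embedded closed $n$-balls $A_i$ with intersection $A$. Choose also a decreasing sequence of solid ellipsoids $L_i$, centred at $0$, with intersection $L$. Put
\[
X_i=A_i\times L_i,\qquad G_i=f_*\omega_{X_i}\cong\theta_*(\omega_{A_i}*\omega_{L_i}).
\]
By the disc theorem, $A_i$ is the image of $E$ under a compactly supported isotopy. By (b) and (c), $G_i$ is therefore obtained from $\delta_0$ by an element of $\cG$ independent of $\kk$.

Adjunction and Verdier duality on the compact space $X_i$ give an isomorphism
\[
\Hom(F,G_i)\cong H^0(X_i;f^{-1}F)^*,
\]
natural in $F$. Applying naturality to $e_F:\kk_N\to F$, we find that
\begin{equation}\label{eq:test}
F\preceq G_i\quad\Longleftrightarrow\quad e_{X_i}(F)\neq0 .
\end{equation}
By continuity of sheaf cohomology on compact sets, $H^0(\Sigma;f^{-1}H)$ is the direct limit of the groups $H^0(X_i;f^{-1}H)$. So \eqref{eq:degree} shows that $H\preceq G_i$ for all $i$ when $\operatorname{char}\kk\neq p$, and that $H\not\preceq G_i$ over $\FF_p$ when $i$ is large. Fix such an $i$ and write $G=G_i$.

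\smallskip
\emph{Step 4: separating the Legendrians.} Over $\FF_p$, the dichotomy gives $R^{3t}G\preceq\tau H$ for all small $t>0$. Choose Hamiltonians $h_1,\dots,h_m$ whose vector fields span $TM$. For $a\in\R^m$, let $\psi_a\in\cG$ be generated by $\sum a_jh_j$. Put $G'=\psi_aR^tG$. We have $\dim\Lambda_G+\dim\Lambda_H<\dim M$. By parametric transversality, $\Lambda_{G'}\cap\Lambda_H=\varnothing$ for almost every small $a$.

Take $t$ and such an $a$ so small that $R^{-t}\leqslant\psi_a\leqslant R^t$ and that the front avoids $\infty$ throughout the isotopy from $G$ to $G'$. Then $G\preceq G'\preceq R^{2t}G$ over every field. Consequently, $H\preceq G'$ if $\operatorname{char}\kk\neq p$. Over $\FF_p$, we have $G'\prec\tau H$, so $H\not\preceq G'$.

It remains to see that $I_\kk(H,G')\in\{0,1\}$ for all $\kk$. Both $H$ and $G$ vanish near $\infty$. Lemma~\ref{lem:zigzag} and Theorem~\ref{thm:dichotomy}(5) give $I_\kk(H,\delta_\infty)=I_\kk(\delta_\infty,G')=0$. Quasi-additivity yields $I_\kk(H,G')\leqslant1$.

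For the lower bound, consider $z=f(0,3)=(10,3,0)$. It lies outside $C+E$, which contains the support of $H$. Hence $I_\kk(H,\delta_z)=0$, and so $\tau^{-1}H\preceq\delta_z$. By \eqref{eq:test}, we have $\delta_z\preceq G\preceq G'$. Thus $I_\kk(H,G')\geqslant0$.

Finally, write $H\cong\varphi'\delta_x$ and $G'\cong\varphi''\delta_x$, with $\varphi',\varphi''\in\cG$ independent of $\kk$. By \eqref{eq:index}, the element $\varphi=(\varphi')^{-1}\varphi''$ has the required properties.
\end{proof}

\section{Proofs of Theorems~\ref{thm:dichotomy}, \ref{thm:spectral} and \ref{thm:qm}}\label{sec:spectral-proof}

In this section, the field is fixed and omitted from the notation for $I$, $c$ and $\mu$.

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
For $y\in N$, we have $\Hom(F,\delta_y)=H^0(F_y)^*$. Therefore,
\begin{equation}\label{eq:germ}
F\preceq\delta_y\quad\Longleftrightarrow\quad\text{the germ of $e_F$ at $y$ is non-zero.}
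\end{equation}

(1) By invariance, we may take $F=\delta_x$. For $0<\varepsilon<\pi$, the stalk of $R^\varepsilon\delta_x$ at $x$ is $\kk[n]$, which vanishes in degree zero. So $R^\varepsilon\delta_x\not\preceq\delta_x$. By \eqref{eq:monotone}, the same holds for every $\varepsilon>0$.

(2) By invariance, we may take $G=\delta_y$. Let $U$ be the open ball of radius $\varepsilon<\pi$ about $y$, so that $R^\varepsilon\delta_y\cong\kk_U[n]$. The space $\Hom(\kk_U[n],\kk_N[n])$ is spanned by the natural morphism $\iota$, and $\iota$ induces an isomorphism on $H^0(N;\cdot)$. The first arrow of \eqref{eq:triangle} also induces an isomorphism on $H^0(N;\cdot)$, because $H^{n-1}(N;F)=H^n(N;F)=0$.

It follows that $R^\varepsilon\delta_y\preceq\tau F$ if and only if $\iota$ lifts to $\tau F$. By \eqref{eq:triangle}, the obstruction to such a lift is
\[
e_F|_U\in H^0(U;F)=\Hom(\kk_U[n],F[n]).
\]
Hence $\delta_y\prec\tau F$ if and only if the germ of $e_F$ at $y$ is zero. Comparing with \eqref{eq:germ} proves (2).

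(3) Apply (2) to the pair $(F,\tau F)$. The second alternative is excluded by (1), so $F\preceq\tau F$. The set $\{j\in\Z\mid\tau^jF\preceq G\}$ is therefore closed downwards.

Since $G$ lies in the orbit of $F$ and $\tau^2=R^{2\pi}$, the inequalities \eqref{eq:sandwich} give $\tau^{-2m}F\preceq G\preceq\tau^{2m}F$ for large $m$. The set contains $-2m$. It does not contain $2m+2$, for otherwise $R^{2\pi}F\preceq F$, contrary to (1). Thus $I(F,G)$ is an integer, and the set equals $\{j\mid j<I(F,G)\}$. By (2), $\tau^iF\not\preceq G$ is equivalent to $G\prec\tau^{i+1}F$. This proves (3).

(4) Let $i=I(F,G)$ and $j=I(G,H)$. By (3),
\[
\tau^{i+j-2}F\preceq H\prec\tau^{i+j+2}F .
\]
The first relation gives $I(F,H)\geqslant i+j-1$. By (2), the second gives $\tau^{i+j+1}F\not\preceq H$, that is, $I(F,H)\leqslant i+j+1$.

(5) There are no non-zero morphisms between $F$ and $\delta_z$ in either direction. By (2), we have $\delta_z\prec\tau F$ and $F\prec\tau\delta_z$. Now apply (3).
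\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Shift and monotonicity follow from the invariance of $\preceq$ and from \eqref{eq:monotone}. Theorem~\ref{thm:dichotomy}(1) gives $c(R^s)=s$. Finiteness and stability then follow from \eqref{eq:sandwich}.

Suppose that spectrality fails. By Lemma~\ref{lem:zigzag}, the validity of $R^t\delta_x\preceq\varphi\delta_x$ is then independent of $t$ near $c(\varphi)$. This contradicts the definition of $c(\varphi)$.

For the triangle inequality, put $q_F(\varphi)=I(F,\varphi F)$. Quasi-additivity for the triple $F,\varphi F,\varphi\psi F$ and \eqref{eq:index} give
\begin{equation}\label{eq:defect}
|q_F(\varphi\psi)-q_F(\varphi)-q_F(\psi)|\leqslant1 .
\end{equation}
Choose $j$ with $q_{\delta_x}(\varphi)\in\{2j+1,2j+2\}$. Then $R^{2\pi j}\delta_x\preceq\varphi\delta_x$ and $R^{2\pi(j+1)}\delta_x\not\preceq\varphi\delta_x$. Hence
\begin{equation}\label{eq:compare}
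|c(\varphi)-\pi q_{\delta_x}(\varphi)|\leqslant2\pi .
\end{equation}
Together, \eqref{eq:defect} and \eqref{eq:compare} imply (5).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
By \eqref{eq:defect}, the homogenization of $q_F$ has defect at most $2$ and differs from $q_F$ by at most $1$; see \cite[Chapter~2]{Cal}. Quasi-additivity shows that
\[
|q_F-q_G|\leqslant|I(F,G)|+|I(G,F)|+2,
\]
so the homogenization does not depend on $F$. By \eqref{eq:compare}, it equals $\mu$.

If $\varphi\leqslant\psi$, then $\varphi^m\leqslant\psi^m$ for all $m\geqslant1$. Hence $\mu$ is monotone. The last assertion follows from \eqref{eq:sandwich} and $\mu(R^s)=s/\pi$.
\end{proof}

\section{Proof of Theorem~\ref{thm:realization}}

The estimate \eqref{eq:within} holds for every sheaf in the orbit. We construct $g$ so that two sheaves make this estimate sharp in opposite directions.

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
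Choose $\varepsilon\in(0,\pi)$ such that, for all $t\in[0,\varepsilon]$,
\begin{equation}\label{eq:eps}
\varphi R^{-t}(\Lambda_x)\cap\Lambda_x=\varnothing\qquad\text{and}\qquad R^{-t}(\Lambda_x)\cap\varphi(\Lambda_x)=\varnothing .
\end{equation}
Put
\[
F_0=\delta_x,\qquad F_1=\tau R^{-\varepsilon}\delta_x\cong R^{\pi-\varepsilon}\delta_{-x}.
\]
For $t\in[0,\pi-\varepsilon]$, the Legendrian $R^t(\Lambda_{-x})$ projects to the points at distance $t$ from $-x$. It is therefore disjoint from $\Lambda_x$. Lemma~\ref{lem:zigzag} provides $\psi\in\cG$, independent of $\kk$, with $\psi\delta_x\cong F_0$ and $\psi\delta_{-x}\cong F_1$.

Let $\rho\in\cG$ be the lift of a path of rotations whose endpoint exchanges $x$ and $-x$. Then $\psi\rho\psi^{-1}$ exchanges $F_0$ and $F_1$. Define $g=\varphi\psi\rho\psi^{-1}$.

Fix a field $\kk$ and put $i=I_\kk(\delta_x,\varphi\delta_x)$. By \eqref{eq:index}, \eqref{eq:eps} and Lemma~\ref{lem:zigzag},
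\begin{align*}
I_\kk(F_0,gF_0)&=I_\kk(\delta_x,\tau\varphi R^{-\varepsilon}\delta_x)=i+1,\\
I_\kk(F_1,gF_1)&=I_\kk(\tau R^{-\varepsilon}\delta_x,\varphi\delta_x)=i-1 .
\end{align*}
By \eqref{eq:within}, the number $\mu_\kk(g)$ is within $1$ of both. Hence $\mu_\kk(g)=i$.
\end{proof}

\section{Proof of Theorem~\ref{thm:descent}}\label{sec:descent-proof}

Throughout this section, $y=-x$ and the time-one map of $\varphi\in\cG$ lies in $\cU$. Nothing is assumed about the path. We first show that the index of $(\delta_x,\varphi\delta_y)$ is detected by the vanishing of a stalk. We then pass this vanishing from $\FF_p$ to $\Q$ through $\Z$.

\begin{lemma}\label{lem:stalk}
For every field $\kk$, there is $j\in\Z$ such that the stalk of $\tau^{-j}\varphi\delta_y$ at $x$ vanishes.
\end{lemma}

\begin{proof}
Put $j=I_\kk(\delta_y,\varphi\delta_x)$, and let $F=\tau^{-j}\varphi\delta_x$ and $G=\tau^{-j}\varphi\delta_y$. Then $I_\kk(\delta_y,F)=0$, and
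\begin{equation}\label{eq:orthogonal}
\Hom(G,F[i])\cong\Hom(\delta_y,\delta_x[i])=0\qquad\text{for all }i\in\Z .
\end{equation}

Let $B$ be the closed hemisphere about $x$. The front of $F$ lies in the interior of $B$, so $R^t(\Lambda_y)$ is disjoint from $\Lambda_F$ for $|t|\leqslant\pi/2$. By Lemma~\ref{lem:zigzag}, $I_\kk(R^t\delta_y,F)=0$ for these $t$. Apply Theorem~\ref{thm:dichotomy}(3) with $t=\pi/2$ and with $t=-\pi/2$. Using Lemma~\ref{lem:twist} and Theorem~\ref{thm:gks}(5), we obtain
\[
\kk_B\cong\tau^{-1}R^{\pi/2}\delta_y\ \preceq\ F\ \preceq\ \tau R^{-\pi/2}\delta_y\cong\omega_B .
\]
So there is a morphism $u:\kk_B\to\omega_B$ that factors through $F$ and induces an isomorphism on $\RG(N;\cdot)$.

The front of $G$ is disjoint from $B$. Hence $G$ is constant, with stalk $V=G_x$, on an open ball containing $B$. For sheaves $P$ supported in $B$, this gives natural isomorphisms
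\[
\Hom(G,P[i])\cong\Hom\big(V,\RG(N;P)[i]\big).
\]
Thus $u$ induces an isomorphism $\Hom(G,\kk_B[i])\to\Hom(G,\omega_B[i])$, and both spaces are isomorphic to $H^{-i}(V)^*$. By \eqref{eq:orthogonal}, this isomorphism factors through zero. Therefore $V=0$.
\end{proof}

\begin{lemma}\label{lem:finite}
Over $\Z$, and for every $j\in\Z$, the stalk $V$ of $\tau^{-j}\varphi\delta_y$ at $x$ has finitely generated cohomology groups.
\end{lemma}

\begin{proof}
Put $\Psi=\tau^{-j}\varphi$ and $P=\Psi^{-1}\delta_x$. Since $\varphi(\Lambda_y)\cap\Lambda_x=\varnothing$, the sheaf $P$ is constant near $y$. The functor $\Psi^{-1}$ is given by a kernel. By the projection formula, it commutes with the derived tensor product by an abelian group $A$. We get isomorphisms, natural in $A$,
\begin{align*}
\Hom(V,A[i])&\cong\Hom(\Psi\delta_y,\delta_x\otimes A[i])\\
&\cong\Hom(\delta_y,P\otimes A[i])\cong H^{i-n}(P_y\otimes A).
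\end{align*}
The last expression commutes with filtered colimits in $A$.

Over $\Z$, the complex $V$ is isomorphic to the sum of its shifted cohomology groups. So $\Hom(H^{-i}(V),\cdot)$ is a direct summand of the functor above, and it also commutes with filtered colimits. Write $H^{-i}(V)$ as the colimit of its finitely generated subgroups. Its identity map then factors through one of them, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
Let $j$ be given by Lemma~\ref{lem:stalk} for $\kk=\FF_p$, and let $V$ be the corresponding stalk over $\Z$. By (a), the derived tensor product $V\otimes\FF_p$ vanishes. Multiplication by $p$ is therefore bijective on the cohomology groups of $V$. These groups are finitely generated by Lemma~\ref{lem:finite}, so they are finite. Hence $V\otimes\Q=0$.

For both $\kk=\FF_p$ and $\kk=\Q$, the sheaf $\tau^{-j}\varphi\delta_y$ is thus constant near $x$ with zero stalk. Theorem~\ref{thm:dichotomy}(5) and \eqref{eq:index} give
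\[
I_{\FF_p}(\delta_x,\varphi\delta_y)=j=I_\Q(\delta_x,\varphi\delta_y).
\]
Since $I_\kk(\delta_x,\delta_y)=0$, quasi-additivity yields $|I_\kk(\delta_y,\varphi\delta_y)-j|\leqslant1$ for both fields. By \eqref{eq:within}, each of $\mu_0(\varphi)$ and $\mu_p(\varphi)$ is within $2$ of $j$. The theorem follows.
\end{proof}

\end{document}
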